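# An Almost-Optimal Distributed Algorithm for Minimum-Cost Flow in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic CONGEST algorithm that computes an exact minimum-cost flow in a directed planar network in $D\cdot n^{o(1)}$ rounds. Here $n$ is the number of vertices, $D$ is the hop diameter, and the capacities, costs and supplies are polynomially bounded integers. The previous bound was $D\cdot n^{1/2+o(1)}$, due to de Vos [SIROCCO 2023], and $\Omega(D)$ rounds are necessary. The result includes minimum-cost perfect matching in planar bipartite networks.

The main tool is a compression theorem. For a directed planar network with $k$ terminals on one face, $\tilde O(k)$ bits describe the cost of routing every vector of terminal supplies, up to polylogarithmic factors in cost and congestion. We apply this theorem to a hierarchy of pieces of the residual network. A scaling algorithm then turns these coarse descriptions into an exact solution.

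## 1 Introduction

Let $G=(V,E)$ be a connected planar graph with $n$ vertices and diameter $D$. Each edge carries at most one arc in each direction. An arc $e$ has a *capacity* $u_e\ge 0$ and a *cost* $c_e$. A vertex $v$ has a *supply* $d_v$, and the supplies sum to zero. All these numbers are integers of magnitude at most $W=n^{O(1)}$. A *feasible flow* is a vector $x$ with $0\le x\le u$ whose net outflow at each vertex $v$ is $d_v$. The *minimum-cost flow* problem asks for a feasible flow that minimizes $c\cdot x$.

We work in the CONGEST model. The vertices of $G$ are processors with $O(\log n)$-bit identifiers. In each synchronous round, a *word* of $O(\log n)$ bits can cross each edge in each direction. A vertex starts with its own supply and the data of its incident arcs, and it must output the flow on those arcs. Even on a cycle this takes $\Omega(D)$ rounds. The notation $\tilde O(\cdot)$ hides powers of $\log n$.

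**Previous work.** Several exact problems on planar networks can be solved in $\tilde O(\mathrm{poly}(D))$ rounds. Li and Parter [14] and Parter [17] computed shortest paths in $\tilde O(D^2)$ rounds. Abd-Elhaleem, Dory, Parter and Weimann [1] reached the same bound for maximum $s$–$t$ flow. Using distance labels from a recent preprint as a black box, Senge [18] obtained $\tilde O(D)$ rounds for shortest paths and a randomized $D\cdot n^{o(1)}$ bound for maximum $s$–$t$ flow. For unweighted bipartite matching, the treewidth algorithm of Izumi, Kitamura, Naruse and Schwartzman [11] gives $\tilde O(D^7)$ rounds. An $\tilde O(D^2)$ bound for unweighted planar matching is reported in [19].

The maximum flow algorithms reduce the problem to shortest paths in the planar dual, and this reduction does not handle costs. For minimum-cost flow, de Vos [5] used an interior point method to obtain $D\cdot n^{1/2+o(1)}$ rounds on planar networks. To our knowledge, every previous bound is polynomial in $n$ even when $D$ is polylogarithmic.

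| Problem on planar networks | Previous bound | This paper |
|---|---|---|
| Maximum $s$–$t$ flow | $\tilde O(D^2)$ [1], $D\cdot n^{o(1)}$ [18], both randomized | $D\cdot n^{o(1)}$, deterministic |
| Minimum-cost flow | $D\cdot n^{1/2+o(1)}$ [5] | $D\cdot n^{o(1)}$, deterministic |

### 1.1 Our results

**Theorem 1.1.** *There is a deterministic CONGEST algorithm that computes an integral minimum-cost flow in a planar network, or reports that no feasible flow exists, in*
$$D\cdot 2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$$
*rounds. All local computations take polynomial time.*

The same bound follows for these problems on planar networks.

- **Minimum-cost bipartite perfect matching.** Direct the edges from one side to the other, with unit capacities and supplies $\pm1$.
- **Minimum-cost maximum $s$–$t$ flow.** Use binary search on the flow value.
- **Negative cycle detection.** Use unit capacities and zero supplies, and test whether the optimum is negative.

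Our second result is the compression theorem (Theorem 4.1), which does not depend on the distributed model.

### 1.2 Our approach

A planar network can be split recursively into pieces that have $O(D)$ terminals on one face. The rest of the network sees a piece only through a convex function, namely the cost of routing a given vector of supplies between its terminals. This function is too large to send. With just two terminals it can have $\Omega(n)$ breakpoints. We therefore need an approximation of nearly linear size, and an exact algorithm that tolerates it.

For the approximation, we record how much flow of a given average length can pass between certain pairs of intervals of terminals. These tests are necessary conditions for routing. We show that they are also sufficient, up to polylogarithmic factors. The difficulty is that the flows that witness different tests may use the same arcs. We represent them by heights on the faces and combine them by pointwise maxima and minima, under which congestion does not add up. Face heights go back to Hassin [10] and Miller and Naor [15], and their lattice structure to Khuller, Naor and Klein [12].

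For exactness, we augment along flows of positive reduced cost, change potentials in large steps, and leave the resulting error to the next scale. Lahn and Raghvendra [13] use this technique on a compressed residual graph for sequential bipartite matching, following Gabow and Tarjan [7] and Asathulla, Khanna, Lahn and Raghvendra [2]. In our version, a piece may incur an error proportional to the progress it has made in the dual objective. We move excess to the boundaries of pieces, as Borradaile et al. [3] do for maximum flow. Haeupler, Jiang and Saranurak [9] give a reduction from exact minimum-cost flow to an approximate primal-dual oracle. We need a reduction in which all excess lies at terminals, and we prove it directly.

### 1.3 Overview of the algorithm

The algorithm builds a hierarchy of pieces once. It then runs $O(\log n)$ scales, each of which shrinks the distance to the optimal dual value by a constant factor, up to a small additive term. A final step rounds the flow.

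> **Algorithm 1.** One scale.
>
> 1. Saturate the arcs of negative reduced cost and empty all other arcs.
> 2. For each level $j=1,\dots,L$, repeat $K=n^{o(1)}$ times, in all pieces $P$ of level $j$ in parallel:
>    - Compress the residual networks of the children of $P$.
>    - Solve one linear program on these descriptions.
>    - Either route part of the excess where the children meet, or change the potentials inside $P$.

**Organization.** Sections 2 and 3 set up duality, face heights and the hierarchy. Section 4 proves the compression theorem. Section 5 derives Theorem 1.1 from a guarantee for one scale. Section 6 describes a scale and Section 7 analyzes it. The appendices construct the hierarchy and round the flow.

## 2 Background

Fix a breadth-first search tree $T$ with root $v_0$. It can be computed in $O(D)$ rounds, together with $n$ and $W$.

On every edge of $T$, add two opposite *artificial* arcs of cost $M=nW+1$ and capacity $H=\|d\|_1+1$. The enlarged instance is feasible. If the original instance is feasible, then no optimum uses an artificial arc. Otherwise, a cycle in its difference from an original feasible flow would change the cost by at most $-M+(n-1)W<0$ per unit. It therefore suffices to solve the enlarged instance. Let $\mathrm{OPT}$ be its optimal value, and put
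$$U=nHM+\sum_e u_e(1+|c_e|)=n^{O(1)}.$$

**Potentials.** A *pseudoflow* is any vector $x$ with $0\le x\le u$. Its *excess* $\mathrm{ex}_v$ is $d_v$ minus the net outflow at $v$. An arc $e=(v,w)$ gives two *residual arcs*:

- $(v,w)$, with capacity $u_e-x_e$ and cost $c_e$;
- $(w,v)$, with capacity $x_e$ and cost $-c_e$.

We write $r_e$ for residual capacities. Given potentials $\pi\in\mathbb R^V$, the *reduced cost* of $e=(v,w)$ is $c^\pi_e=c_e-\pi_v+\pi_w$. Let $z^+=\max(z,0)$ and $z^-=\max(-z,0)$. The *length* of a residual arc is $\ell_e=(c_e^\pi)^+$. Define
$$\mathrm{dual}(\pi)=\pi\cdot d-\sum_{\text{arcs }e}u_e(c_e^\pi)^-,\qquad \Gamma(x,\pi)=\sum_{\text{residual }e}r_e(c_e^\pi)^- .$$
Thus $\Gamma\ge0$ measures the failure of complementary slackness. Expanding the definitions gives
$$\mathrm{dual}(\pi)+\Gamma(x,\pi)=c\cdot x+\pi\cdot\mathrm{ex}.\tag{1}$$
By linear programming duality, $\max_\pi \mathrm{dual}(\pi)=\mathrm{OPT}$. We always normalize $\pi_{v_0}=0$. For a change $p$ of the potentials, let
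$$\mathrm{viol}(p)=\sum_{\text{residual }e=(v,w)}r_e\,(p_v-p_w-\ell_e)^+ .$$

**Lemma 2.1.** *Pushing a residual flow $y$ with $0\le y\le r$ increases $\Gamma$ by at most $\ell\cdot y$. Replacing $\pi$ by $\pi+p$ increases $\Gamma$ by at most $\mathrm{viol}(p)$.*

*Proof.* The push changes the right side of (1) by $c^\pi\cdot y\le\ell\cdot y$ and leaves $\mathrm{dual}(\pi)$ unchanged. The second claim follows from $(c^\pi_e-z)^-\le(c_e^\pi)^-+(z-\ell_e)^+$ with $z=p_v-p_w$. ∎

**Lemma 2.2.** *For all potentials, $\|\pi\|_\infty\le U-\mathrm{dual}(\pi)$. For every pseudoflow, $c\cdot x\ge \mathrm{OPT}-2U\|\mathrm{ex}\|_1$.*

*Proof.* Consider the artificial arcs on the tree path from $v_0$ to a vertex that maximizes $|\pi_v|$. They give
$$\mathrm{dual}(\pi)\le\|d\|_1\|\pi\|_\infty-H(\|\pi\|_\infty-nM)\le U-\|\pi\|_\infty .$$
Since $|\mathrm{OPT}|\le U$, optimal potentials have norm at most $2U$. Substituting them in (1) proves the second claim. ∎

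**Heights.** A *plane network* is a directed multigraph with nonnegative capacities $r$ and lengths $\ell$, drawn in the plane without crossings. It has terminals $1,\dots,k$ on the outer face, which are joined to infinity by disjoint rays in this cyclic order. We regard the rays as part of the drawing. *Gap* $i$ is the face between rays $i$ and $i+1$. Gap $0$, also called gap $k$, lies between rays $k$ and $1$.

A *height function* $\varphi$ assigns a real number to each face. Let $\nabla\varphi(e)$ be the difference between the heights on the two sides of $e$. Then $\nabla\varphi$ is conserved at non-terminals. With the appropriate sign convention, its net outflow at terminal $i$ is $\varphi(i)-\varphi(i-1)$.

Conversely, every flow conserved at non-terminals equals $\nabla\varphi$ for some $\varphi$ with $\varphi(0)=0$. Indeed, the rays extend it to a circulation, and face boundaries span the circulations of a plane graph.

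**Lemma 2.3.** *Suppose that $\nabla\varphi_i\ge0$ for every member of a finite family. If $\varphi$ is the pointwise maximum or minimum of the family, then $0\le\nabla\varphi(e)\le\max_i\nabla\varphi_i(e)$ on every arc $e$.*

*Proof.* If each of several numbers increases by an amount in $[0,z]$, then so do their maximum and their minimum. ∎

A nonnegative flow $y$ has *congestion* at most $\gamma$ if $y\le\gamma r$. Its *cost* is $\ell\cdot y$. We apply both terms to $\varphi$ through $y=\nabla\varphi$. Under maxima and minima, congestion is bounded by the largest congestion, and cost by the sum of the costs.

## 3 Preliminaries

**Parameters and precision.** Let $\eta=2^{-\lambda}$, where $\lambda=\Theta(\log n)$ is an integer. All stored flows and potentials lie *on the grid*, meaning that they are multiples of $\eta$. With the integer constant $C_0\ge2$ of Theorem 4.1, set
$$L=\left\lceil\Big(\frac{\log n}{\log\log n}\Big)^{1/3}\right\rceil,\quad A=(C_0\lambda^3)^{L+1},\quad \alpha=A^L,\quad\theta=\frac1{120\alpha\lambda},\quad K=\frac{8\alpha\lambda}{\theta}.$$
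We assume that $n$ exceeds a constant, so that $A,\alpha,1/\theta,K\le n$. Smaller instances are solved at a single vertex.

A quantity is *negligible* if it is at most $\eta n^{O(1)}$, where the exponent does not depend on the choice of $\lambda$. We take $\lambda/\log n$ to be a sufficiently large constant. Then all negligible quantities below are less than $1/100$, and $1/\eta$ exceeds every fixed polynomial in $n$ and $U$ that we use.

**Pieces.** A *piece* is a graph formed by a subset of $E$. Its nodes are copies of vertices of $G$, and a vertex may have several copies in one piece. Some nodes are designated as terminals. Each edge of a piece carries its residual arcs.

**Lemma 3.1.** *In $\tilde O(D)$ rounds one can deterministically construct pieces at levels $0,\dots,L$ with the following properties.*

- **(P1)** *The pieces of each level partition $E$. Each piece is a plane network with $O(D)$ terminals. A piece of level $0$ is a single edge with two terminals.*
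- **(P2)** *Every copy of $v_0$ is a terminal. A non-terminal is the only copy of its vertex at that level.*
- **(P3)** *A piece $P$ of level $j\ge1$ is obtained from $2^{O((\log n)/L)}$ pieces of level $j-1$, its children, by identifying some terminals that are copies of the same vertex. Every terminal of $P$ comes from terminals of children. The other nodes that come from terminals of children are the* joints *of $P$, denoted $Z_P$. Every vertex other than $v_0$ is a joint of exactly one piece.*
- **(P4)** *Each piece has a leader, which knows the order of its terminals and the identifications among its children. At level $0$, the leader is an endpoint of the edge. All leaders of one level can exchange $m$ words each with the leaders of their parents in $O(D)+m\,2^{O((\log n)/L)}$ rounds.*

The proof is in Appendix A. There are at most $n^2$ pieces in total. By (P3), the non-terminals of a piece are its own joints and those of its descendants.

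## 4 Compressed Plane Networks

Fix a plane network with $k$ terminals. For $b\in\mathbb R^k$, let $f(b)$ be the least cost of a flow of congestion at most $1$ whose net outflow is $b$ at the terminals and zero elsewhere. If there is no such flow, let $f(b)=\infty$. A function $g$ is a *$\gamma$-approximation* of $f$ if
$$f(b/\gamma)\le g(b)\le f(b)\qquad\text{for all }b .$$
It is then also a $\gamma'$-approximation for every $\gamma'\ge\gamma$.

Let $\mathcal C$ be the set of powers of two in $[\eta,1/\eta]$, and let $\mathcal H=\mathcal C\cup\{0\}$. In this section, the capacities and lengths lie on the grid. The total capacity, the total length and $k^2|\mathcal H|$ are each at most $1/\eta$.

**Tests.** Take a balanced binary tree of intervals of $\{1,\dots,k\}$. A *split* is an ordered pair $(X,Y)$ of sibling intervals, in either order. Every pair $(i,j)$ with $i\ne j$ lies in $X\times Y$ for exactly one split. A *test* of the split is a product $I\times J$ of nonempty intervals $I\subseteq X$ and $J\subseteq Y$ of one of four kinds:

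1. $J=Y$;
2. $I=X$;
3. $I$ is a suffix of $X$ and $J$ is a suffix of $Y$;
4. $I$ is a prefix of $X$ and $J$ is a prefix of $Y$.

**The sketch.** Suppose that we have a $\gamma$-approximation $\tilde f$ of $f$, where $\gamma\ge1$. For a test $I\times J$ and $h\in\mathcal H$, let $\kappa_h(I,J)$ be the largest $t\in\mathcal C$ for which some vector $b$ satisfies
$$b\ge0\text{ on }I,\qquad b\le 0\text{ on }J,\qquad b=0\text{ elsewhere},\qquad \sum_{i\in I}b_i=t,\qquad \tilde f(b)\le th .$$
If there is no such $t$, let $\kappa_h(I,J)=0$.

Introduce variables $\xi_{ijh}\ge0$ for $i\ne j$ and $h\in\mathcal H$. They stand for flow from $i$ to $j$ along paths of length about $h$. Call $\xi$ *valid* if
$$\sum_{(i,j)\in I\times J}\xi_{ijh}\le2\kappa_h(I,J)\qquad\text{for all tests }I\times J\text{ and all }h.\tag{2}$$
Decreasing entries preserves validity. The *sketch* is the function
$$g(b)=\min\Big\{\sum_{i,j,h}\frac h2\,\xi_{ijh}\ :\ \xi\text{ is valid and }\sum_{j,h}(\xi_{ijh}-\xi_{jih})=b_i\text{ for all }i\Big\}.$$

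**Theorem 4.1.** *The sketch is a $(C_0\lambda^3\gamma)$-approximation of $f$, for an absolute constant $C_0$. It can be encoded by $O(k\lambda^3)$ integers of $O(\lambda)$ bits each.*

We start with the size bound and the easier inequality.

**Lemma 4.2.** *The sketch has an encoding of the stated size, and $g\le f$.*

*Proof.* Fix a split, $h\in\mathcal H$ and $t\in\mathcal C$. The condition $\kappa_h(I,J)\ge t$ is preserved when $I$ or $J$ grows. For tests of the first two kinds, record for each left end of the variable interval the least right end that meets the condition. For the other two kinds, record the shortest suitable $J$ for each $I$. This takes $O(|X|+|Y|)$ integers, for a total of $O(k\lambda^2\log k)$.

Now decompose an optimal flow for $b$ into simple paths between terminals, and discard the cycles. Assign each path to the least $h\in\mathcal H$ that is at least its length. This defines a vector $\xi$ with net outflow $b$ and objective value at most $f(b)$.

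Suppose that the left side of (2) equals $\mu>0$. Then $\mu\le1/\eta$. Any amount $t\le\mu$ can be sent from $I$ to $J$ at cost at most $th$ by scaling the corresponding paths. So can the amount $t=\eta$, along just one of them. As $\tilde f\le f$, we get $\kappa_h(I,J)\ge\mu/2$. Hence $\xi$ is valid. ∎

### 4.1 Routing one band

Fix $h$ and a split $(X,Y)$ with $X$ to the left of $Y$, and let $m=\max X$. Let $\xi$ be a valid vector supported on this split and this $h$. We omit the index $h$. The *mass* of a set of pairs is the sum of its entries, and $\mu$ is the total mass. To route $\xi$, we need a height function whose value on gap $z$ is
$$F(z)=\sum_{i\le z<j}\xi_{ij}.$$
The function $F$ rises from $0$ to $F(m)=\mu$ and then falls back to $0$. We first treat a single band of heights.

**Lemma 4.3.** *Let $0\le a<a+t\le\mu$. There is a height function $\beta$ with values in $[0,t]$, with $\nabla\beta\ge0$, congestion at most $2\gamma$ and cost at most $4\gamma th$, such that on the gaps*
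$$F(z)\le a\ \Rightarrow\ \beta(z)=0,\qquad F(z)\ge a+t\ \Rightarrow\ \beta(z)=t.$$

*Proof.* Consider a test $I\times J$ of mass at least $t$, and write $\kappa=\kappa_h(I,J)$. By (2), $t\le2\kappa$. The definition of $\kappa$ gives a vector $b$ with $f(b/\gamma)\le\kappa h$. Multiply the corresponding flow by $\gamma t/\kappa$. The result sends $t$ units from $I$ to $J$, with congestion at most $2\gamma$ and cost at most $\gamma th$.

Truncate its height function to $[0,t]$. By Lemma 2.3, the gradient stays nonnegative and both bounds still hold. Call the result a *witness* of the test. It equals $0$ on the gaps $z<\min I$ and $z\ge\max J$. It equals $t$ on the gaps with $\max I\le z<\min J$.

Let $[i_0,j_0)$ be the interval of gaps where $F>a$, and let $[i_1,j_1)$ be the interval where $F\ge a+t$. Then $i_0\le i_1\le m<j_1\le j_0$. Each of the following four tests has mass at least $t$, so it has a witness.

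| Witness | Test | Lower bound on mass | Equals $0$ for | Equals $t$ on |
|---|---|---|---|---|
| $\beta_1$ | $[i_0,i_1]\times Y$ | $F(i_1)-F(i_0-1)$ | $z<i_0$ | $[i_1,m]$ |
| $\beta_2$ | $X\times[j_1,j_0]$ | $F(j_1-1)-F(j_0)$ | $z\ge j_0$ | $[m,j_1)$ |
| $\beta_3$ | $[i_0,m]\times[j_1,\max Y]$ | $F(j_1-1)-F(i_0-1)$ | $z<i_0$ | $[m,j_1)$ |
| $\beta_4$ | $[\min X,i_1]\times[m+1,j_0]$ | $F(i_1)-F(j_0)$ | $z\ge j_0$ | $[i_1,m]$ |

The function
$$\beta=\min\{\max(\beta_1,\beta_3),\ \max(\beta_2,\beta_4)\}$$
vanishes on the gaps outside $[i_0,j_0)$ and equals $t$ on $[i_1,j_1)$. Lemma 2.3 gives the remaining claims. ∎

### 4.2 Combining the bands

Adding many bands could create large congestion. Instead, we refine a single height function, using all bands of the same thickness in one maximum.

**Lemma 4.4.** *Suppose in addition that all entries of $\xi$ are multiples of $\eta^2$. There is a height function $\varphi\ge0$ that equals $F$ on all gaps, with $\nabla\varphi\ge0$, congestion $O(\gamma\lambda)$ and cost $O(\gamma\lambda\mu h)$.*

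*Proof.* We process the thicknesses $t=1/\eta,\ 1/(2\eta),\dots,\eta^2$ in this order. Before processing $t$, we maintain $\varphi\ge0$ everywhere and
$$F-4t\le\varphi\le F\quad\text{on the gaps}.\tag{3}$$
Since $X\times Y$ is a test, $\mu\le2/\eta$. So we can start with $\varphi=0$.

For each $a\in\{0,t,2t,\dots\}$ with $a+t\le\mu$, let $\beta_a$ be given by Lemma 4.3. If $t>\eta^2$, replace $\varphi$ by
$$\varphi'=\max\Big\{\varphi,\ \max_a\big[\min(\varphi,\,a-3t)+3\beta_a\big]\Big\}.\tag{4}$$

Fix a gap. If $\beta_a=0$ there, the term for $a$ is at most $\varphi\le F$. If $\beta_a>0$, then $F>a$ and the term is at most $a$. Thus $\varphi'\le F$.

If $F\ge t$ at this gap, choose $a$ with $a+t\le F<a+2t$. Then $\beta_a=t$, and (3) gives $\varphi+3t\ge F-t\ge a$. The term for $a$ is therefore $\min(\varphi+3t,a)=a>F-2t$. If $F<t$, then $\varphi'\ge0>F-2t$. So (3) holds for $t/2$.

In the last step, $t=\eta^2$, we use $4\beta_a$ in place of $3\beta_a$ in (4). Every value of $F$ is now a multiple of $t$. At a gap, either $\beta_a=0$, or $\beta_a=t$ and $F\ge a+t$. In both cases the term for $a$ is at most $F$. If $F>0$, the term for $a=F-t$ equals $\min(\varphi+4t,F)=F$. Hence the final function equals $F$ on every gap.

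In every step, Lemma 2.3 gives
$$0\le\nabla\varphi'\le\nabla\varphi+4\max_a\nabla\beta_a .$$
The congestion grows by at most $8\gamma$. There are at most $\mu/t$ bands, so the cost grows by at most $16\gamma\mu h$. There are $3\lambda+1$ steps. ∎

*Proof of Theorem 4.1.* By Lemma 4.2, it remains to prove $f(b/(C_0\lambda^3\gamma))\le g(b)$ when $g(b)$ is finite. Take an optimal $\xi$ and round its entries down to multiples of $\eta^2$.

Group the rounded entries by $h$, by the depth of their split, and by its direction. There are $O(\lambda^2)$ groups. In a left-to-right group, apply Lemma 4.4 to each split. The resulting functions are nonnegative, and their supports on the gaps are disjoint. Their maximum therefore agrees with their sum on the gaps, so its gradient has the net outflow of the whole group. Its congestion is $O(\gamma\lambda)$, and its cost is at most the sum of their costs. Right-to-left groups are handled by reflecting the drawing, which preserves the family of tests.

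Next consider a remainder $t\in(0,\eta^2)$ of one entry. Apply Lemma 4.3 with $a=0$ to the vector that has only this entry. This routes the remainder at cost at most $4\gamma th$. The flow is at most $t$ on every arc, and it is zero on arcs of capacity zero. Together, the remainders put at most $k^2|\mathcal H|\eta^2\le\eta$ on each arc, so they add at most $1$ to the congestion.

The sum of all these flows has net outflow $b$, congestion $O(\gamma\lambda^3)$ and cost $O(\gamma\lambda)\,g(b)$. Divide it by $C_0\lambda^3\gamma$. ∎

## 5 The Scaling Algorithm

Sections 6 and 7 prove the following guarantee.

**Lemma 5.1.** *Suppose that a scale receives grid potentials $\pi_0$ with $\Delta=\mathrm{OPT}-\mathrm{dual}(\pi_0)\le U$. It returns a pseudoflow $x$ and potentials $\pi$, both on the grid, such that $\|\mathrm{ex}\|_1$ is negligible, $\|\pi\|_\infty\le4U$, and*
$$\Gamma(x,\pi)\le(\Delta+2)/10 .$$
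*It uses polynomial local time and $D\cdot2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$ rounds.*

The next lemma is proved in Appendix B.

**Lemma 5.2.** *From a grid pseudoflow with negligible $\|\mathrm{ex}\|_1$ and cost at most $\mathrm{OPT}+1/2$, an integral optimum can be computed deterministically in $O(D\log n)$ rounds.*

*Proof of Theorem 1.1.* Start with zero potentials, for which $\Delta\le\sum_eu_e|c_e|\le U$. Give each scale the potentials returned by the previous one. By (1) and Lemma 2.2, the output of a scale satisfies
$$\mathrm{OPT}-\mathrm{dual}(\pi)\le\Gamma(x,\pi)+6U\|\mathrm{ex}\|_1\le(\Delta+3)/10 .$$
Thus $\Delta\le U$ is preserved, and $\Delta\le1$ after $O(\log U)$ scales. One more scale gives
$$c\cdot x=\mathrm{dual}(\pi)+\Gamma(x,\pi)-\pi\cdot\mathrm{ex}\le\mathrm{OPT}+1/2 .$$
Now apply Lemma 5.2. ∎

## 6 Algorithm for Each Scale

We describe three procedures and then the iteration that uses them. The procedures assume $\|\pi\|_\infty\le4U$, so that the residual networks meet the size conditions of Section 4. Lemma 7.2 verifies this assumption.

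### 6.1 Compressing the pieces

Let $f_P$ be the function $f$ of Section 4 for the current residual network of a piece $P$. The procedure **Compress** computes sketches $g_P$ from the bottom up. At level $0$, the leader knows $f_P$ and forms the sketch with $\tilde f=f_P$.

At a higher level, the leader of $P$ receives the sketches of its children $Q$. For a vector $b$ on the terminals and joints of $P$, define
$$\hat g_P(b)=\min\sum_Qg_Q(b_Q).$$
The minimum is over vectors $b_Q$ whose entries add up to $b$ under the identifications in (P3). The leader forms $g_P$ with $\tilde f$ equal to the restriction of $\hat g_P$ to vectors that vanish on the joints. Each $\kappa_h(I,J)$ is found by solving linear programs of polynomial size.

**Lemma 6.1.** *Every $g_P$ is an $A$-approximation of $f_P$. If $b$ vanishes on the joints, then $\hat g_P(b)\le f_P(b)$.*

*Proof.* For such $b$, the same minimization with $f_Q$ in place of $g_Q$ gives exactly $f_P(b)$. So if each $g_Q$ is a $\gamma$-approximation of $f_Q$, then $\tilde f$ is a $\gamma$-approximation of $f_P$. By Theorem 4.1, each level loses a factor of $C_0\lambda^3$. ∎

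### 6.2 Recovering flows and potentials

In the next two lemmas, $P$ has level $j\ge1$, and $\rho\ge\eta$ is a fixed negligible bound on the rounding errors.

**Lemma 6.2 (Route).** *Suppose that the leader of $P$ has a vector $b$ with $\hat g_P(b)<\infty$. One downward pass computes a grid flow $y$ in $P$ with $0\le y\le r$ and $\ell\cdot y\le\hat g_P(b)$. Its net outflow differs from $b/\alpha$ by at most $\rho$ in the $1$-norm over all nodes of $P$.*

*Proof.* First multiply $b$ by $A^j/\alpha\le1$, which does not increase $\hat g_P(b)$.

A leader of a piece $R$ that holds a vector $b$ solves the program for $\hat g_R(b)$ and rounds all variables $\xi$ down to multiples of $A\eta$. Let $b_Q$ be the resulting net outflow in child $Q$. The leader sends $b_Q/A$ to $Q$. Rounding down preserves validity, so
$$\sum_Qf_Q(b_Q/A)\le\sum_Qg_Q(b_Q)\le\hat g_R(b).$$
A child of positive level extends its vector by zero on its joints and continues in the same way. By Lemma 6.1, the total cost never increases. A child of level $0$ routes its vector optimally, and it can do so on the grid.

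After $j$ divisions by $A$, the intended net outflow is the original vector divided by $\alpha$. Each rounded variable contributes at most $2A\eta$ to the error, and there are $n^{O(1)}$ variables. ∎

For potentials we use the conjugate $g^*(q)=\max_b\,(q\cdot b-g(b))$. Lemma 6.1 gives
$$g_Q^*(q/A)\le f_Q^*(q)\le g_Q^*(q).\tag{5}$$
We need three more facts.

- By linear programming duality, $f_Q^*(q)$ is the minimum of $\mathrm{viol}$, summed over the arcs of $Q$, among all extensions of $q$ to the nodes of $Q$.
- By the definition of $\hat g_P$, we have $\hat g_P^*(q)=\sum_Qg^*_Q(q)$, where each child reads $q$ on its own terminals.
- Since decreasing entries preserves validity, $g_Q^*(q)=\max_{\xi\text{ valid}}\sum\xi_{ijh}(q_i-q_j-h/2)^+$. In particular, truncating all entries of $q$ to an interval does not increase $g_Q^*$.

**Lemma 6.3 (Extend).** *Suppose that the leader of $P$ has a vector $q$ on its terminals and joints. Let $q$ vanish on the terminals and satisfy $\|q\|_\infty\le\sigma\le\eta^{-2}$. One downward pass computes a grid vector $p\in\mathbb R^V$, supported on the non-terminals of $P$, such that*
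$$\mathrm{viol}(p)\le\hat g_P^*(q)+\rho,\qquad |p_v-q_v/\alpha|\le2\eta\quad\text{for }v\in Z_P.$$

*Proof.* First multiply $q$ by $A^j/\alpha$, which does not increase $\hat g^*_P(q)$. A leader that holds $q$ sends each child $Q$ the values of $q/A$ on the terminals of $Q$, rounded toward zero to the grid. A child of positive level extends these values to its joints so as to minimize $\hat g_Q^*$, and continues. By the third fact, it can keep all values in $[-\sigma,\sigma]$.

Write the vector received by $Q$ as $q'/A$, so that $q'$ and $q$ differ by at most $A\eta$ on each terminal. Let $r(Q)$ be the total capacity of $Q$. By the first fact and (5), there is an extension $\bar q$ of $q'$ to all nodes of $Q$ whose violation in $Q$ is
$$f_Q^*(q')\le g_Q^*(q)+2A\eta\,r(Q).$$
Applying (5) to the children of $Q$ gives $\hat g_Q^*(\bar q/A)\le f_Q^*(q')$. The extension chosen by $Q$ is at least as good. At level $0$, the violation of $q'/A$ is itself at most $f_Q^*(q')$. Thus each level adds at most $2A\eta U$ to the bound.

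All copies of a node undergo the same divisions and roundings, so they end with the same value. The terminals of $P$ keep the value zero. By (P2), this defines a vector $p$ on $V$, and arcs outside $P$ have no violation. The rounding error at a joint of $P$ is at most $\eta(1+1/A+\cdots)\le2\eta$. ∎

### 6.3 One iteration

At the start of a scale, we set $x_e=u_e$ on arcs of negative reduced cost and $x_e=0$ elsewhere. This makes $\Gamma=0$. Every piece $P$ of positive level receives a *budget* $B_P=n^{-2}$. We process the levels $1,\dots,L$ in order, with $K$ iterations per level.

In an iteration, the leader of $P$ collects the excesses of its joints and computes $S=\sum_{v\in Z_P}|\mathrm{ex}_v|$. Let $\zeta=2\alpha\rho/\theta$, which is negligible. If $S\le\zeta$, the piece does nothing.

Otherwise, it runs Compress on its descendants and sets $\sigma=\theta B_P/S$. Write $\|b\|=\sum_{v\in Z_P}|b_v|$. The leader computes
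$$\nu=\max\{\sigma\|b\|-\hat g_P(b)\ :\ b_v\text{ lies between }0\text{ and }\mathrm{ex}_v\text{ for all }v\in Z_P\}.\tag{6}$$
The entries of $b$ on the terminals are unrestricted. Since the signs at the joints are fixed, (6) is a linear program. It is bounded and $b=0$ is feasible. Its dual is
$$\nu=\min\Big\{\hat g^*_P(q)+\sum_{v\in Z_P}\big(\sigma|\mathrm{ex}_v|-q_v\mathrm{ex}_v\big)^+\ :\ q=0\text{ on the terminals}\Big\}.\tag{7}$$
Truncating $q$ to $[-\sigma,\sigma]$ increases neither term of (7). The piece now takes one of two steps.

**Flow step, if $\nu\ge\theta^2B_P$.** Since $\theta^2B_P=\sigma\theta S$, an optimal $b$ has $\|b\|\ge\theta S$ and $\hat g_P(b)\le\sigma\|b\|$. Scale it down until $\|b\|=\theta S$. By convexity,
$$\hat g_P(b)\le\theta^2B_P.\tag{8}$$
Call Route and push the resulting flow.

**Potential step, if $\nu<\theta^2B_P$.** Take an optimal $q$ with $\|q\|_\infty\le\sigma$. Both terms of (7) are nonnegative, so
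$$\hat g_P^*(q)\le\theta^2B_P,\qquad\sum_{v\in Z_P}q_v\mathrm{ex}_v\ge\sigma S-\nu\ge\theta B_P/2.\tag{9}$$
Call Extend and replace $\pi$ by $\pi+p$. Then multiply $B_P$ by $1+\theta/(2\alpha)$.

## 7 Analysis of the Algorithm

### 7.1 Correctness

Pieces of the same level share no arcs. A potential step changes only non-terminals, and a flow step affects other pieces only through the excess at their terminals. We may therefore analyze simultaneous steps one at a time. A scale has at most $n^2K\le n^3$ steps, so a negligible error per step is negligible in total.

**Lemma 7.1.** *A piece $P$ takes fewer than $K/2$ flow steps. Its steps increase $\Gamma$ by at most $B_P/20$ in total, plus a negligible amount, where $B_P$ is its final budget.*

*Proof.* Initially $S\le3U\le1/\eta$. A flow step occurs only if $S>\zeta\ge\eta$. By Lemma 6.2, it replaces $S$ by at most
$$S-\theta S/\alpha+\rho\le\big(1-\theta/(2\alpha)\big)S .$$
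There are thus at most $1+(2\alpha/\theta)\ln\eta^{-2}<4\alpha\lambda/\theta=K/2$ flow steps. By (8) and Lemma 2.1, they increase $\Gamma$ by at most $4\alpha\lambda\theta B_P$ in total.

By (9) and Lemmas 2.1 and 6.3, a potential step that raises the budget by $\delta$ increases $\Gamma$ by at most $2\alpha\theta\delta+\rho$. The increments $\delta$ sum to at most $B_P$. Finally, $4\alpha\lambda\theta+2\alpha\theta\le1/20$. ∎

The next lemma shows that the budgets grow only as the dual objective improves.

**Lemma 7.2.** *The following statements hold throughout the scale.*

1. $\mathrm{dual}(\pi)\ge\mathrm{dual}(\pi_0)+\frac9{10}\sum_P(B_P-n^{-2})-\frac1{100}$.
2. $\|\pi\|_\infty\le4U$ *and* $\sum_PB_P\le2\Delta+2$.
3. *Every piece of a completed level ended its iterations with $S\le\zeta$.*

*Proof.* We argue by induction over the steps. We first show that, as long as statement 1 has held, so have the other two.

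Since $\mathrm{dual}(\pi_0)=\mathrm{OPT}-\Delta\ge-2U$, statement 1 and Lemma 2.2 give $\|\pi\|_\infty\le3U+1\le4U$. The initial budgets sum to at most $1$. So statement 1 and $\mathrm{dual}(\pi)\le\mathrm{OPT}$ give the bound on the budgets. In particular $B_P\le1/\eta$ and $\sigma\le\eta^{-2}$, and the assumptions of all three procedures hold.

A budget starts at $n^{-2}\ge\eta$, and each potential step multiplies it by $1+\theta/(2\alpha)$. A piece therefore takes fewer than $4\alpha\lambda/\theta=K/2$ potential steps. By Lemma 7.1, it becomes idle within its $K$ iterations, and it then stays idle. This is statement 3.

It remains to preserve statement 1. Flow steps do not affect it. Consider a potential step in $P$ that raises $B_P$ by $\delta=\theta B_P/(2\alpha)$. Let $\omega$ be the total absolute excess at the joints of lower levels. Each lower piece left at most $\zeta$ there, and each later flow step added at most $\rho$. So $\omega$ is negligible.

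The vector $p$ is supported on $Z_P$ and on joints of lower levels. By (9) and Lemma 6.3,
$$p\cdot\mathrm{ex}\ge\delta-2\eta S-\omega\|p\|_\infty,\qquad \mathrm{viol}(p)\le 2\alpha\theta\delta+\rho\le\delta/10+\rho .$$
Equation (1) and Lemma 2.1 now give
$$\mathrm{dual}(\pi+p)-\mathrm{dual}(\pi)\ge\tfrac9{10}\delta-2\eta S-\rho-\omega\|p\|_\infty.\tag{10}$$
In particular, $\mathrm{dual}(\pi+p)\ge-4U-\|p\|_\infty/2$. Lemma 2.2 then yields
$$\|p\|_\infty\le\|\pi\|_\infty+\|\pi+p\|_\infty\le9U+\|p\|_\infty/2 .$$
Hence $\|p\|_\infty\le18U$, and all error terms in (10) are negligible. Summing (10) over the potential steps so far proves statement 1. ∎

At the end of the scale, Lemmas 7.1 and 7.2 give
$$\Gamma\le\frac{2\Delta+2}{20}+\frac1{100}\le\frac{\Delta+2}{10}.$$
Every vertex other than $v_0$ is a joint. The argument that bounds $\omega$ therefore shows that their total absolute excess is negligible. The excesses sum to zero, so the excess at $v_0$ is negligible too. This proves the output guarantees of Lemma 5.1.

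### 7.2 Efficiency

By (P1) and Theorem 4.1, a sketch has $O(D\log^3n)$ words. Route and Extend send $O(D)$ grid numbers of polynomial magnitude to each child. Terminal excesses are passed upward in the same way, starting from level $0$. By (P4), an iteration takes $\tilde O(D)\cdot2^{O((\log n)/L)}$ rounds.

A scale has $LK=\tilde O(\alpha^2)$ iterations, and $\alpha=2^{O(L^2\log\log n)}$. Its round complexity is therefore
$$D\cdot2^{O\left((\log n)/L+L^2\log\log n\right)}=D\cdot2^{O((\log n)^{2/3}(\log\log n)^{1/3})}.$$
The leaders solve polynomially many linear programs, each of polynomial size and bit length. This completes the proof of Lemma 5.1.

## 8 Conclusion

The round complexity of exact minimum-cost flow in planar networks is $D$, up to a factor of $n^{o(1)}$. Three questions remain open.

- Can the bound be improved to $\tilde O(D)$? Our sketches lose a polylogarithmic factor at every level.
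- Does the method extend to optional supplies, as needed for maximum-weight matchings that need not be perfect? The usual super-source destroys planarity.
- Can the sketches be composed in almost-linear work and subpolynomial parallel depth?

## Appendix A: Construction of the Pieces

We use two published results. Ghaffari and Haeupler [8] compute a planar embedding deterministically in $O(D\log n)$ rounds, so that each vertex learns the clockwise order of its edges. A maximal matching in a graph of bounded degree can be computed deterministically in $O(\log^*n)$ CONGEST rounds [4, 16]. Our clustering follows Frederickson's topology trees [6].

**A linear layout.** Traverse $T$ depth first. At a vertex $v$, process the edges other than the parent edge in clockwise order, starting just after the parent edge. At the root, start anywhere.

- For a non-tree edge, create one position, owned by $v$.
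- For an edge to a child $w$, create a position owned by $v$, then a position owned by $w$, and then visit $w$.

Every edge now has two positions. The positions can be numbered in $O(D)$ rounds from subtree counts. The layout has three properties.

(a) The position pairs of the edges do not interleave. Indeed, the non-tree edges are disjoint curves outside a thin disc around $T$, and the two positions of a tree edge are consecutive.

(b) The positions owned by a vertex and its descendants form an interval.

(c) If a position of $v$ lies between two positions of $w\ne v$, then $v$ is a proper descendant of $w$, and all positions of $v$ lie between those two.

**Clusters.** Define a tree $\mathcal B$ whose nodes are the edges of $G$. The parent of an edge with first position $i>1$ is the edge that has position $i-1$. This tree has maximum degree three.

By (a), the positions form a balanced string of parentheses. The descendants of a pair, including the pair itself, occupy a substring $(s_1)s_2$, where $s_1$ is the string inside the pair and $s_2$ is the longest balanced string after it. Thus they form an interval. A *cluster* is a connected subset of $\mathcal B$ with at most three leaving edges. Its positions form an interval minus at most three subintervals, and hence at most four maximal intervals.

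Start with singleton clusters. In the tree obtained by contracting the clusters, call an edge *eligible* if one of its ends has degree at most two. In one stage, merge clusters along a maximal matching of eligible edges. A merged set has at most $2+3-2=3$ leaving edges, so it is again a cluster.

If there are $N\ge2$ clusters, more than half have degree at most two. So there are at least $N/4$ eligible edges. Each meets at most four eligible edges, counting itself, and the matching has at least $N/16$ edges. After $O(\log n)$ stages, one cluster remains. Divide the stages into $L$ groups of $O((\log n)/L)$ stages. Level $j$ consists of the clusters after group $j$.

**Pieces.** The piece of a cluster has a node $(v,I)$ for every maximal interval $I$ of the cluster and every vertex $v$ that owns a position in $I$. Each edge joins the nodes that contain its two positions. The node $(v,I)$ is a terminal if $v=v_0$ or if $v$ owns a position outside $I$. At level $0$, both nodes are declared terminals.

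Property (P2) is immediate. Merging clusters only merges intervals, which identifies terminals as required in (P3). A vertex $v\ne v_0$ is a joint exactly at the first positive level at which one maximal interval contains all its positions.

For (P1), suppose that $v$ owns positions both inside and outside $I$. By (b), it is the owner of an end of $I$ or an ancestor of that owner. So a piece has at most $8(D+1)$ terminals.

To draw the piece, put its positions on a horizontal line and draw its edges above the line. By (a), they do not cross. Join the positions of each node by a tree below the line. By (c), these trees can be drawn disjointly, and the tree of a terminal is not enclosed by another tree. So we can draw a downward ray from each terminal's tree. Contracting the trees gives a plane network whose terminals are ordered by position. Parallel arcs are drawn next to their edge.

**Communication.** Let $T_i$ be the tree path followed by the traversal from position $i$ to position $i+1$. For the last position, let it be the trivial path. Each tree edge lies on at most two of these paths.

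A cluster communicates over its own edges and the paths $T_i$ of its positions. Each of its maximal intervals contributes a subtree of $T$, of diameter at most $2D$. Since the cluster is connected in $\mathcal B$, its edges connect these at most four subtrees. Its communication graph therefore has diameter $O(D)$. Every edge of $G$ serves at most three clusters of one stage.

The leader of a cluster is the owner of its first position. Clusters adjacent in $\mathcal B$ contain consecutive positions, so their communication graphs meet. One round of the matching algorithm can thus be simulated in $O(D)$ rounds, and the whole construction takes $\tilde O(D)$ rounds.

A vertex can tell from the ends of the intervals whether it gives a terminal. Each leader collects its $O(D)$ terminals in $O(D)$ rounds. Pipelining along a breadth-first tree of the parent's communication graph gives the bound in (P4). The identifications are determined by the vertex identifiers and intervals, which a child attaches to its messages. This proves Lemma 3.1. ∎

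## Appendix B: Rounding the Flow

Orient the edges of $G$ arbitrarily. For an edge $e$, let $\psi_e(z)$ be the least cost of sending net flow $z$ over the arcs that it carries. This function is defined on an interval with integer ends, and it is linear between consecutive integers. At an integer, its value is attained by integral arc flows. Extend $\psi_e$ to all reals by charging $\Lambda=2U+1$ per unit beyond the interval. The extended function is $\Lambda$-Lipschitz.

Route the remaining excess of $x$ along $T$, ignoring capacities. This gives net edge flows $z$ on the grid that meet all supplies exactly, and
$$\sum_e\psi_e(z_e)\le c\cdot x+n\Lambda\|\mathrm{ex}\|_1<\mathrm{OPT}+1.$$

Let $z^0$ be the integral flow on $T$ that meets the supplies. The circulation $z-z^0$ equals $\nabla\varphi$ for a height function $\varphi$ on the faces of $G$, with values on the grid. A walk around $T$ changes face only when it passes an end of a non-tree edge. So the heights are prefix sums over the positions of Appendix A. One upward and one downward pass on $T$ give each vertex the heights of its incident faces.

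For $\tau\in\{0,\eta,\dots,1-\eta\}$, put
$$z^\tau=z^0+\nabla\lfloor\varphi+\tau\rfloor .$$
This flow is integral and meets all supplies. Moreover, $z^\tau_e\in\{\lfloor z_e\rfloor,\lceil z_e\rceil\}$, and its average over $\tau$ is $z_e$. Hence the average of $\sum_e\psi_e(z_e^\tau)$ equals $\sum_e\psi_e(z_e)$.

Fix the $\lambda$ bits of $\tau$ one at a time, always choosing the half with the smaller average. Each choice takes $O(D)$ rounds on $T$. The final value of $\sum_e\psi_e(z_e^\tau)$ is an integer less than $\mathrm{OPT}+1$. If some edge were outside its interval, this value would be at least $\Lambda-U\ge\mathrm{OPT}+1$. So $z^\tau$ gives a feasible integral flow of cost $\mathrm{OPT}$. This proves Lemma 5.2. ∎

## References

1. Y. Abd-Elhaleem, M. Dory, M. Parter, O. Weimann. Distributed maximum flow in planar graphs. PODC 2025.
2. M. K. Asathulla, S. Khanna, N. Lahn, S. Raghvendra. A faster algorithm for minimum-cost bipartite perfect matching in planar graphs. SODA 2018.
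3. G. Borradaile, P. Klein, S. Mozes, Y. Nussbaum, C. Wulff-Nilsen. Multiple-source multiple-sink maximum flow in directed planar graphs in near-linear time. FOCS 2011.
4. R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. *Information and Control*, 1986.
5. T. de Vos. Minimum cost flow in the CONGEST model. SIROCCO 2023.
6. G. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. *SIAM J. Comput.*, 1985.
7. H. Gabow, R. Tarjan. Faster scaling algorithms for network problems. *SIAM J. Comput.*, 1989.
8. M. Ghaffari, B. Haeupler. Distributed algorithms for planar networks I: Planar embedding. PODC 2016.
9. B. Haeupler, Y. Jiang, T. Saranurak. Combinatorial minimum cost flow in almost-linear time on dense graphs. arXiv:2610.32556.
10. R. Hassin. Maximum flow in $(s,t)$ planar networks. *Inform. Process. Lett.*, 1981.
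11. T. Izumi, N. Kitamura, T. Naruse, G. Schwartzman. Fully polynomial-time distributed computation in low-treewidth graphs. SPAA 2022. arXiv:2205.14897.
12. S. Khuller, J. Naor, P. Klein. The lattice structure of flow in planar graphs. *SIAM J. Discrete Math.*, 1993.
13. N. Lahn, S. Raghvendra. A faster algorithm for minimum-cost bipartite matching in minor-free graphs. SODA 2019. arXiv:1807.04802.
14. J. Li, M. Parter. Planar diameter via metric compression. STOC 2019.
15. G. Miller, J. Naor. Flow in planar graphs with multiple sources and sinks. *SIAM J. Comput.*, 1995.
16. A. Panconesi, R. Rizzi. Some simple distributed algorithms for sparse networks. *Distributed Computing*, 2001.
17. M. Parter. Distributed planar reachability in nearly optimal time. DISC 2020.
18. S. Senge. Exact shortest paths and maximum flow in planar networks in the CONGEST model. arXiv:2611.02256.
19. S. Senge. LAIF: Autoresearch for the rest of us. arXiv:2612.01141, Section 10.7.2.
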